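\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\II}{\mathbf{1}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Concentration by Comparison with Ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
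We prove a comparison theorem of Gromov--L\'evy type for dependent random variables. Among all
spin systems with pair interactions of given strength, and all Lipschitz functions on them, the
least concentrated is the magnetisation of the zero-field Ising ferromagnet. The spin spaces, the
signs of the interactions, the external fields and the temperature are arbitrary, and the
inequality is attained. It yields sharp variance, transportation and isoperimetric bounds. The
proof rests on a needle decomposition in which the needles are ferromagnets. As applications, we
replace the Dobrushin condition by the exact threshold on $\ZZ^d$, and we obtain concentration at
the threshold itself, with tails $\exp(-t^4/(6N^3))$ in the mean-field case and
$\exp(-bt^{16}/N^{15})$ in the plane.
\end{abstract}

\noindent\textbf{AMS subject classifications:} 60E15, 60K35, 82B20.\\
\textbf{Keywords:} concentration inequality, comparison theorem, needle decomposition,
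Dobrushin condition, Ising model.

\section{Introduction}
A spin system with pair interactions is a probability measure on a product space
$\Omega=\Omega_1\times\dots\times\Omega_N$ of the form
\begin{equation}\label{eqmu}
\mu(\dd x)=\frac1Z\exp\Big(\sum_{i<j}\psi_{ij}(x_i,x_j)\Big)\prod_{i=1}^N\nu_i(\dd x_i).
\end{equation}
We say that it has strength at most $K=(K_{ij})$ if the mixed second differences of $\psi_{ij}$
are bounded by $4K_{ij}$. The simplest example is the zero-field Ising ferromagnet
\begin{equation}\label{eqpiK}
\pi_K(\sigma)\propto\exp\Big(\sum_{i<j}K_{ij}\sigma_i\sigma_j\Big),\qquad \sigma\in\{-1,1\}^N.
\end{equation}

For such systems, $(\tanh K_{ij})$ is a Dobrushin interdependence matrix. If its norm is less than
one, then the Glauber dynamics has positive coarse Ricci curvature, after sufficiently many steps,
and Lipschitz functions have Gaussian tails (\cite{Ollivier}, \cite{Paulin}). This approach stops
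short of the phase transition. On $\ZZ^2$ it requires $\tanh K<1/4$, while the Ising model is
critical at $\tanh K=\sqrt2-1$. The multi-step curvature of \cite{Paulin} does reach the critical
point of the Curie--Weiss model. There it uses a mixing time estimate specific to that model, and
it gives the tail bound $2\exp(-t^2/(CN^{3/2}\log N))$, although the magnetisation has quartic
tails.

The Riemannian result behind the curvature method is more precise than a Gaussian bound. The
Gromov--L\'evy theorem identifies the worst space, a sphere, and the worst function on it, the
distance from a pole. We show that spin systems have such a model space too. If $\mu$ has strength
at most $K$, and $f$ changes by at most $c_i$ when its $i$th argument is changed, then
\begin{equation}\label{eqmain}
\E_\mu\big(\ee^{f}\big)\,\E_\mu\big(\ee^{-f}\big)\le
\Big(\E_{\pi_K}\exp\Big(\frac12\sum_i c_i\sigma_i\Big)\Big)^2 .
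\end{equation}
Equality holds for $\mu=\pi_K$ and $f=\frac12\sum_i c_i\sigma_i$. No smallness, monotonicity,
symmetry or mixing assumption is made. Thus an upper bound on the magnetisation of one ferromagnet
becomes a concentration inequality for every Lipschitz function of every system of the same
strength. This includes spin glasses, random field models, Potts models of either sign and vector
models, with arbitrary boundary conditions.

The proof has three steps. First, we write $\mu$ as a mixture of Ising ferromagnets in external
fields, all of which give the same mean to a prescribed function. Second, on a ferromagnet, the
FKG inequality allows us to replace $f$ by a linear function. Third, the fields are removed by the
inequality of Ding, Song and Sun \cite{DSS}, which is the one deep result that the proof quotes.

Some limitations should be stated. Inequality \eqref{eqmain} is sharp, and so are the variance
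bound and the two-set isoperimetric bound below. The one-sided tail bound that follows from it
loses a constant factor in the exponent (a factor of two for independent variables), and in the
Gaussian bound we remove this loss only for additive functions. We treat only bounded pair
interactions. We also make no claim about the speed of the Glauber dynamics.

The paper is arranged as follows. Section \ref{SecPrelim} fixes the notation and lists the
correlation inequalities that we need. Section \ref{SecResults} states the needle decomposition,
the comparison theorem and their consequences. Section \ref{SecApp} treats the high temperature
regime, the mean-field and tree thresholds, and lattice models up to the critical point. The
concentration bounds are proved in Section \ref{SecProofs}.

We close with the related literature. Concentration under Dobrushin type conditions is studied in
\cite{Kulske} and \cite{Chatterjee}, and the corresponding covariance estimate is due to F\"ollmer
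\cite{Follmer}. For ferromagnetic Ising models, Gaussian concentration is known throughout the high
temperature phase, from the logarithmic Sobolev inequality of \cite{BD}, and from finitary codings
\cite{CGT}. At the critical point of the Curie--Weiss model, Chatterjee and Dey \cite{CD} obtain
quartic tails for the magnetisation. The spectral conditions of \cite{BB} and \cite{EKZ} exploit
cancellations between couplings of opposite signs. Our bounds ignore such cancellations, so for
mean-field spin glasses those results are the stronger ones. Comparisons of zero-field spin glasses
with ferromagnets through random cluster measures can be found in \cite{Newman97}.

Needle decompositions go back to \cite{LS}, and their use for products of integrals to \cite{KLS}.
Klartag \cite{Klartag} used them to prove the Gromov--L\'evy theorem. Our extreme point argument
follows the approach of Fradelizi and Gu\'edon \cite{FG}. The closest earlier work on the discrete
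cube is \cite{ES} and \cite{EKZ}, where a measure is decomposed by linear tilts that preserve the
mean of a test function. In \cite{EKZ} the needles are Ising models of rank one. Here we move one
coupling at a time, so that the geometry of the interactions is retained. Dominating a Lipschitz
function by a linear one is Newman's device for covariances of associated variables
\cite{Newman84}, and the product form of \eqref{eqmain} is in the spirit of Maurey's property
$(\tau)$ \cite{Maurey}.

\section{Preliminaries}\label{SecPrelim}
Throughout, $[N]:=\{1,\dots,N\}$, and $K$ is a symmetric $N\times N$ matrix with non-negative
entries and zero diagonal. We write $\mu(f)$ or $\E_\mu(f)$ for the integral of $f$.

\subsection{Interaction strength and Lipschitz functions}
\begin{definition}[Systems of strength at most $K$]
Let $\Omega_1,\dots,\Omega_N$ be measurable spaces. The class $\G(K)$ consists of the probability
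measures \eqref{eqmu}, where $\nu_i$ is any probability measure on $\Omega_i$, and the $\psi_{ij}$
are bounded measurable functions satisfying
\begin{equation}\label{eqstrength}
|\psi_{ij}(a,b)-\psi_{ij}(a',b)-\psi_{ij}(a,b')+\psi_{ij}(a',b')|\le 4K_{ij}
\end{equation}
for all $a,a'\in\Omega_i$ and $b,b'\in\Omega_j$.
\end{definition}
External fields and boundary conditions can be absorbed in the measures $\nu_i$, so they play no
role in this definition. For Ising spins or unit vectors with $\psi_{ij}(a,b)=J_{ij}\,a\cdot b$, we
can take $K_{ij}=|J_{ij}|$. For Potts spins with $\psi_{ij}(a,b)=J_{ij}\II[a=b]$, we can take
$K_{ij}=|J_{ij}|/2$.

\begin{definition}[Lipschitz functions]
For $c\in[0,\infty)^N$, let $d_c(x,y):=\sum_i c_i\II[x_i\ne y_i]$. A measurable function
$f:\Omega\to\R$ is \emph{$c$-Lipschitz} if $|f(x)-f(y)|\le d_c(x,y)$ for all $x,y$. When all the
$c_i$ equal $1$, we call it \emph{$1$-Lipschitz}, and omit the subscript $c$ from all notations.
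\end{definition}

\subsection{The model ferromagnet}
For $F\subset[N]$ and $g\in\R^F$, let $\av{\cdot}_{F,g}$ denote the expectation under the measure
on $\{-1,1\}^F$ proportional to
\begin{equation}\label{eqferro}
\exp\Big(\sum_{i<j,\ i,j\in F}K_{ij}\sigma_i\sigma_j+\sum_{i\in F}g_i\sigma_i\Big).
\end{equation}
The case $F=[N]$, $g=0$ is the measure $\pi_K$, whose expectation we denote by $\E_K$. All of our
bounds are expressed through the following quantities.
\begin{definition}[Quantities of the model space]
Let $M_c:=\sum_i c_i\sigma_i$ be the \emph{magnetisation} with weights $c$, and let
\[
V_c:=\E_K\big(M_c^2\big),\qquad
\Lambda_c(\lambda):=\log\E_K\big(\ee^{\lambda M_c}\big),\qquad
I_c(t):=\sup_{\lambda\ge0}\big(\lambda t-\Lambda_c(\lambda)\big).
\]
The \emph{susceptibility} $\chi(K)$ is the operator norm of the matrix
$(\E_K(\sigma_i\sigma_j))_{i,j}$. In particular, $V_c\le\chi(K)\sum_ic_i^2$.
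\end{definition}
Note that $M_c/2$ is $c$-Lipschitz. We use three facts about the measures \eqref{eqferro}. For the
first two, see Chapter 3 of \cite{FV}.
\begin{enumerate}
\item \emph{FKG inequality.} For every $g$, any two increasing functions have non-negative
covariance.
\item \emph{Griffiths inequalities.} If $g\ge0$, then products of spins have non-negative
expectations and non-negative covariances. Consequently their expectations increase with each
coupling, with each $g_i$, and with $F$.
\item \emph{Ding--Song--Sun inequality} (Theorem 1.1 of \cite{DSS}). For every $g\in\R^F$,
$h\in[0,\infty)^F$ and $i\in F$,
\begin{equation}\label{eqDSS}
\av{\sigma_i}_{F,g+h}-\av{\sigma_i}_{F,g-h}\le 2\av{\sigma_i}_{F,h}.
\end{equation}
\end{enumerate}
Taking $h$ supported on $j$ in \eqref{eqDSS}, letting it tend to zero, and then enlarging $F$, we
get
\begin{equation}\label{eqDSScov}
\av{\sigma_i\sigma_j}_{F,g}-\av{\sigma_i}_{F,g}\av{\sigma_j}_{F,g}\le\E_K(\sigma_i\sigma_j).
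\end{equation}

\section{Results}\label{SecResults}
Section \ref{SecNeedle} contains the needle decomposition. The comparison theorem and its
consequences for variances and tails are in Section \ref{SecConc}, and the transportation and
isoperimetric forms are in Section \ref{SecIso}.

\subsection{Needle decomposition}\label{SecNeedle}
\begin{definition}[Needle]
A probability measure on $\Omega$ is a \emph{needle} if there is a set $F\subset[N]$ such that the
coordinates outside $F$ are deterministic, each coordinate in $F$ takes exactly two values, and
these values can be labelled $\pm1$ so that the law of the labels is \eqref{eqferro} for some
$g\in\R^F$.
\end{definition}
The couplings of a needle are therefore equal to $K_{ij}$, and in particular they are all
ferromagnetic. The labelling may differ from needle to needle.

\begin{thm}[Needle decomposition]\label{needlethm}
Suppose that $\Omega$ is finite. Let $\mu\in\G(K)$, and let $u:\Omega\to\R$ satisfy $\mu(u)=0$.
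Then $\mu$ is a finite convex combination of needles $\mu_\alpha$, each of which satisfies
$\mu_\alpha(u)=0$.
\end{thm}
\begin{proof}
Fix a base point $o\in\Omega$. By moving functions of one variable from $\psi_{ij}$ into $\nu_i$
and $\nu_j$, we can assume that $\psi_{ij}(o_i,\cdot)=\psi_{ij}(\cdot,o_j)=0$, and then
$|\psi_{ij}|\le4K_{ij}$ by \eqref{eqstrength}. So $\G(K)$ is a continuous image of a compact set of
parameters, and
\[\G_u:=\{\rho\in\G(K):\rho(u)=0\}\]
is compact. Its convex hull is a compact convex set of finite dimension. Every point of the hull is
a finite convex combination of extreme points, and the extreme points belong to $\G_u$. It is
enough to show that every extreme point $\rho$ is a needle.

We use the following observation. Suppose that $w:\Omega\to\R$ satisfies
\begin{equation}\label{eqw}
\rho(w)=0,\qquad \rho(uw)=0,\qquad (1+\epsilon w)\rho\in\G(K)\ \text{ for all sufficiently small }
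|\epsilon|.
\end{equation}
Then $\rho$ is the midpoint of the two elements $(1\pm\epsilon w)\rho$ of $\G_u$, so $w$ vanishes
on the support of $\rho$.

The support of $\rho$ is a product $S_1\times\dots\times S_N$. If $w$ depends on $x_i$ alone, and
$\rho(w)=0$, then the last condition in \eqref{eqw} holds, because only $\nu_i$ is changed. The
first two conditions are two linear equations for a function on $S_i$. Hence $|S_i|\le2$ for every
$i$.

Let $F:=\{i:|S_i|=2\}$, and label the two values by $\sigma_i=\pm1$. A function of two signs is the
sum of an affine function and a multiple of their product, and the coefficient of the product is a
quarter of the mixed second difference. Thus
\begin{equation}\label{eqrho}
\rho(\sigma)\propto\exp\Big(\sum_{i<j,\ i,j\in F}J_{ij}\sigma_i\sigma_j+\sum_{i\in F}g_i\sigma_i\Big),
\qquad |J_{ij}|\le K_{ij},\quad g\in\R^F.
\end{equation}
Conversely, every measure of the form \eqref{eqrho} on $S_1\times\dots\times S_N$ belongs to
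$\G(K)$, as we see by extending each label to a function from $\Omega_i$ to $\{-1,1\}$.

For $i\in F$, let $m_i:=\rho(\sigma_i)$ and $\gamma_i:=\rho(u\sigma_i)$. If $\gamma_i=0$, then
$w=\sigma_i-m_i$ satisfies \eqref{eqw}, which is impossible. After exchanging the two labels at
some sites, we can therefore assume that $\gamma_i>0$ for every $i\in F$. This preserves the form
\eqref{eqrho}.

Suppose now that $J_{ij}<K_{ij}$ for some $i<j$ in $F$, and let
\[w:=\gamma_j(\sigma_i-m_i)-\gamma_i(\sigma_j-m_j).\]
Then $\rho(w)=0$, and $\rho(uw)=\gamma_j\gamma_i-\gamma_i\gamma_j=0$. We can write
$1+\epsilon w=A+\epsilon(\gamma_j\sigma_i-\gamma_i\sigma_j)$, where the constant $A$ tends to $1$
as $\epsilon\to0$. For small $|\epsilon|$ this is a positive function of $(\sigma_i,\sigma_j)$.
Multiplying $\rho$ by it changes $g_i$ and $g_j$, and adds
\[
\frac14\log\frac{A^2-\epsilon^2(\gamma_i-\gamma_j)^2}{A^2-\epsilon^2(\gamma_i+\gamma_j)^2}
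\]
to $J_{ij}$. The other parameters are unchanged. This quantity is positive for both signs of
$\epsilon$, and it tends to zero with $\epsilon$. So the new coupling lies in $[-K_{ij},K_{ij}]$,
and $w$ satisfies \eqref{eqw}. Since $w$ does not vanish on the support of $\rho$, we have a
contradiction. Hence $J_{ij}=K_{ij}$ for all $i<j$ in $F$, and $\rho$ is a needle.
\end{proof}
\begin{remark}
The constraint $\mu_\alpha(u)=0$ is what removes frustration. The signs of the covariances
$\gamma_i$ provide a single labelling in which every coupling can be pushed upwards.
\end{remark}

\subsection{Concentration bounds}\label{SecConc}
The following is our main result. From now on the spin spaces are arbitrary, unless stated
otherwise.
\begin{thm}[Comparison theorem]\label{mainthm}
For every $\mu\in\G(K)$, every $c$-Lipschitz function $f$, and every $\lambda\in\R$,
\begin{equation}\label{eqcomparison}
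\E_\mu\big(\ee^{\lambda f}\big)\,\E_\mu\big(\ee^{-\lambda f}\big)\le
\Big(\E_K\big(\ee^{\lambda M_c/2}\big)\Big)^2.
\end{equation}
Equality holds for $\mu=\pi_K$ and $f=M_c/2$.
\end{thm}
The same argument gives the optimal form of F\"ollmer's covariance estimate in this class.
\begin{thm}[Variance and covariance bounds]\label{covthm}
Let $\mu\in\G(K)$, let $f$ be $c$-Lipschitz, and let $f'$ be $c'$-Lipschitz. Then
\[
|\Cov_\mu(f,f')|\le\frac14\sum_{i,j}c_ic'_j\,\E_K(\sigma_i\sigma_j),
\quad\text{and in particular}\quad \Var_\mu(f)\le\frac{V_c}4 .
\]
Equality holds for $\mu=\pi_K$, $f=M_c/2$ and $f'=M_{c'}/2$.
\end{thm}
\begin{thm}[Tail bounds]\label{tailthm}
For every $\mu\in\G(K)$, every $c$-Lipschitz function $f$ with $c\neq0$, and every $t\ge0$,
\begin{equation}\label{eqtail}
\PP_\mu\big(f(X)-\E_\mu(f)\ge t\big)\le\exp(-2I_c(t))\le\exp\Big(-\frac{t^2}{V_c}\Big).
\end{equation}
If, moreover, $f(x)=\sum_if_i(x_i)$, then
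\begin{equation}\label{eqhoeffding}
\PP_\mu\big(f(X)-\E_\mu(f)\ge t\big)\le\exp\Big(-\frac{2t^2}{V_c}\Big).
\end{equation}
The same bounds hold for the lower tail.
\end{thm}
\begin{remark}
For $K=0$ we have $V_c=\sum_ic_i^2$. Then \eqref{eqhoeffding} is Hoeffding's inequality, and
\eqref{eqtail} is McDiarmid's inequality with half of the exponent. We do not know whether
\eqref{eqhoeffding} holds for all $c$-Lipschitz functions.
\end{remark}

\subsection{Transportation and isoperimetric bounds}\label{SecIso}
Let $W_1$ be the Wasserstein distance with respect to $d_c$, let $D(\cdot\|\cdot)$ be the relative
entropy, and let $d_c(A,B):=\min_{x\in A,y\in B}d_c(x,y)$.
\begin{thm}[Transportation and isoperimetry]\label{isothm}
Suppose that $\Omega$ is finite, and $\mu\in\G(K)$. For all probability measures $\rho_1,\rho_2$ on
$\Omega$,
\begin{equation}\label{eqtransport}
D(\rho_1\|\mu)+D(\rho_2\|\mu)\ge2I_c\big(W_1(\rho_1,\rho_2)\big).
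\end{equation}
For all non-empty sets $A,B\subset\Omega$,
\begin{equation}\label{eqiso}
\mu(A)\mu(B)\le\exp\big(-2I_c(d_c(A,B))\big).
\end{equation}
\end{thm}
\begin{remark}
The exponent in \eqref{eqiso} is optimal for every $K$ and $c$. Take $k$ independent copies of
$\pi_K$, for which the function $I_c$ is replaced by $kI_c(\cdot/k)$. For $0<t<\sum_ic_i$, let $A$
and $B$ be the events that the total magnetisation is at least $kt$, and at most $-kt$. They are at
distance at least $kt$, and by Cram\'er's theorem the product of their probabilities is
$\exp(-2kI_c(t)+o(k))$. In this sense, opposite Hamming balls in the ferromagnet play the role of
opposite caps on the sphere.
\end{remark}

\section{Applications}\label{SecApp}
To apply the above results, we only need to bound the magnetisation of a ferromagnet. Section
\ref{SecHigh} does this at high temperature. In Sections \ref{SecMF} and \ref{SecLattice}, we reach
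the critical point, using the following lemma. Let
\[m(h):=\frac1N\sum_i\av{\sigma_i}_{[N],h}\]
be the mean magnetisation in the constant field $h\ge0$.
\begin{lemma}\label{ratelemma}
Suppose that $H:[0,1)\to[0,\infty)$ is non-decreasing, and $h\ge H(m(h))$ for every $h\ge0$. Then
$I(t)\ge N\int_0^{t/N}H(s)\,\dd s$ for $0\le t\le N$, and $I(t)=\infty$ for $t>N$.
\end{lemma}
\begin{proof}
We have $\Lambda'(h)=Nm(h)$, and $m$ is an increasing homeomorphism from $[0,\infty)$ to $[0,1)$.
Hence $I(t)=N\int_0^{t/N}m^{-1}(s)\,\dd s$ for $t<N$, and $m^{-1}\ge H$. The case $t=N$ follows by
monotonicity, and the case $t>N$ from $\Lambda(\lambda)\le\lambda N$.
\end{proof}

\subsection{High temperature}\label{SecHigh}
\begin{proposition}[Beyond the Dobrushin condition]
Let $\mu\in\G(K)$, and let $f$ be $c$-Lipschitz. Then
\[
\PP_\mu\big(|f(X)-\E_\mu(f)|\ge t\big)\le2\exp\Big(-\frac{t^2}{\chi(K)\sum_ic_i^2}\Big).
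\]
If the matrix $\Theta:=(\tanh K_{ij})$ has operator norm less than $1$, then
$\chi(K)\le1/(1-\|\Theta\|)$. If every site interacts with at most $\Delta$ others,
$\tanh K_{ij}\le\theta$, and $(\Delta-1)\theta<1$, then
\[\chi(K)\le\frac{1+\theta}{1-(\Delta-1)\theta}.\]
\end{proposition}
\begin{proof}
The tail bound is \eqref{eqtail}. By Fisher's inequality \cite{Fisher}, $\E_K(\sigma_i\sigma_j)$ is
at most the sum, over the self-avoiding paths from $i$ to $j$, of the product of $\tanh K_{kl}$
along the path. Summing over all paths instead gives the entries of $(\mathrm{Id}-\Theta)^{-1}$,
and hence the first bound on $\chi(K)$. For the second, there are at most
$\Delta(\Delta-1)^{k-1}$ self-avoiding paths of length $k\geq1$ from $i$, and the norm of a symmetric
non-negative matrix is at most its largest row sum.
\end{proof}
\begin{remark}
The first bound on $\chi(K)$ recovers Theorem 4.3 of \cite{Chatterjee} with interdependence matrix
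$\Theta$. With $\Delta=2$, the second one applies to a Markov chain whose transition densities are
bounded above and below, and have Birkhoff contraction coefficient at most $\theta$. Theorem
\ref{covthm} then shows that every $c$-Lipschitz function of the trajectory has variance at most
$\frac{1+\theta}{4(1-\theta)}\sum_ic_i^2$, for any initial distribution.
\end{remark}

\subsection{The mean-field and tree thresholds}\label{SecMF}
For $0\le x\le1$, let
\[\Phi(x):=\int_0^x(\artanh s-s)\,\dd s\ge\frac{x^4}{12}.\]
This is the large deviation rate function of the magnetisation in the critical Curie--Weiss model
(see \cite{Ellis}).
\begin{proposition}[Concentration at the threshold]\label{critprop}
Let $\mu\in\G(K)$, let $f$ be $1$-Lipschitz, and let $t\ge0$.
\begin{enumerate}
\item If $\sum_jK_{ij}\le1$ for every $i$, then $I(t)\ge N\Phi(t/N)$ for $t\le N$, and
\[\PP_\mu\big(|f(X)-\E_\mu(f)|\ge t\big)\le2\exp\Big(-\frac{t^4}{6N^3}\Big).\]
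\item If every site interacts with at most $\Delta$ others, where $\Delta\ge3$, and
$(\Delta-1)\tanh K_{ij}\le1$ for all $i,j$, then
\[\PP_\mu\big(|f(X)-\E_\mu(f)|\ge t\big)\le2\exp\Big(-\frac{t^4}{27N^3}\Big).\]
\end{enumerate}
\end{proposition}
\begin{proof}
The required bounds on $m(h)$ are of a classical type (see \cite{Thompson}), and we include their
proof. Fix a constant field $h\ge0$. Consider the ferromagnet on any subgraph of the interaction
graph, with magnetisations $m_i$. Let primes refer to the model in which one further edge $ij$ has
been deleted, and let $\theta_{ij}:=\tanh K_{ij}$. Since $\ee^{K_{ij}\sigma_i\sigma_j}$ is
proportional to $1+\theta_{ij}\sigma_i\sigma_j$, the Griffiths inequalities give
\begin{equation}\label{eqedge}
m_i=\frac{m_i'+\theta_{ij}m_j'}{1+\theta_{ij}\av{\sigma_i\sigma_j}'}
\le\frac{m_i'+\theta_{ij}m_j'}{1+\theta_{ij}m_i'm_j'},
\quad\text{that is,}\quad
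\artanh m_i\le\artanh m_i'+\artanh(\theta_{ij}m_j').
\end{equation}
An isolated site has magnetisation $\tanh h$.

For the first claim, let $x$ be the largest magnetisation of a site in the full graph. It also
bounds the magnetisations in all subgraphs. By convexity, $\artanh(\theta_{ij}x)\le K_{ij}x$.
Deleting the edges at a maximising site one at a time, we obtain $\artanh x\le h+x$. As
$m(h)\le x$, Lemma \ref{ratelemma} applies with $H(s)=\artanh s-s$, and the claim follows from
\eqref{eqtail}.

For the second claim, let $\theta:=1/(\Delta-1)\le1/2$. Now let $x$ be the largest magnetisation of
a site of degree at most $\Delta-1$, over all subgraphs. When an edge is deleted, both of its
endpoints become such sites. So \eqref{eqedge} and the power series of $\artanh$ give
\[\artanh x\le h+(\Delta-1)\artanh(\theta x)\le h+x+\theta^2(\artanh x-x).\]
Hence $h\ge\frac34(\artanh x-x)\ge x^3/4$. By the first part of \eqref{eqedge}, every site has
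magnetisation at most $(1+\theta)x\le3x/2$. Lemma \ref{ratelemma} thus applies with
$H(s)=2s^3/27$, and gives $I(t)\ge t^4/(54N^3)$.
\end{proof}
\begin{remark}
The first claim covers the critical Curie--Weiss model, where $K_{ij}=1/N$. There it extends the
quartic tails of \cite{CD} from the magnetisation to all Lipschitz functions. It also gives
\[V\le\int_0^\infty4t\,\ee^{-t^4/(12N^3)}\,\dd t\le7N^{3/2},\]
so \eqref{eqtail} yields the Gaussian bound of \cite{Paulin} without the logarithm, as anticipated
there. For finite spin spaces, Theorem \ref{isothm} becomes
\[\mu(A)\mu(B)\le\exp\big(-2N\Phi(d(A,B)/N)\big).\]
For opposite Hamming balls in the critical Curie--Weiss model, at distance proportional to $N$, the
two sides agree up to a factor $\ee^{o(N)}$. None of these bounds requires the interactions to be
ferromagnetic or homogeneous.
\end{remark}

\subsection{Lattice models up to the critical point}\label{SecLattice}
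Let $d\ge2$. For the nearest neighbour Ising model on $\ZZ^d$ with coupling $\beta$, let $\beta_c$
be the critical point, $\chi_d(\beta):=\sum_x\av{\sigma_0\sigma_x}$ the susceptibility, and
$m_d(h)$ the magnetisation at $\beta_c$ in the field $h>0$. We quote the following results.
\begin{enumerate}
\item $\chi_d(\beta)<\infty$ for $\beta<\beta_c$ (\cite{ABF}).
\item $m_d(h)\le B_dh^{1/\delta}$ for all $h>0$, with $\delta=15$ if $d=2$ (\cite{CGN1}), and
$\delta=3$ if $d\ge5$ (\cite{AF}).
\item $m_d(h)\to0$ as $h\to0$ for $d\ge3$ (\cite{ADS}).
\end{enumerate}
\begin{proposition}[Nearest neighbour systems on $\ZZ^d$]\label{latticeprop}
Consider any spin system on a set of $N$ sites of $\ZZ^d$, with arbitrary fields and boundary
conditions, and with nearest neighbour interactions of strength at most $\beta$. Let $f$ be
$1$-Lipschitz, and write $p(t):=\PP_\mu(|f(X)-\E_\mu(f)|\ge t)$.
\begin{enumerate}
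\item If $\beta<\beta_c$, then $p(t)\le2\exp(-t^2/(\chi_d(\beta)N))$.
\item If $\beta\le\beta_c$, then for constants $b_d>0$ depending only on $d$,
\[
p(t)\le2\exp\Big(-b_2\frac{t^{16}}{N^{15}}\Big)\ \text{ for }d=2,\qquad
p(t)\le2\exp\Big(-b_d\frac{t^{4}}{N^{3}}\Big)\ \text{ for }d\ge5.
\]
\item If $\beta\le\beta_c$, then for every $d\ge2$ and $\epsilon>0$, there is $b=b(d,\epsilon)>0$
such that $p(\epsilon N)\le2\ee^{-bN}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $K_{ij}=\beta$ for neighbouring sites. By the Griffiths inequalities,
$\chi(K)\le\chi_d(\beta)$ if $\beta<\beta_c$, and $m(h)\le m_d(h)$ if $\beta\le\beta_c$. The first
claim follows from \eqref{eqtail}. For the second, Lemma \ref{ratelemma} applies with
$H(s)=(s/B_d)^\delta$, and gives $I(t)\ge t^{\delta+1}/((\delta+1)B_d^\delta N^\delta)$. For the
third, choose $h>0$ with $m_d(h)\le\epsilon/2$. Then $\Lambda(h)\le hN\epsilon/2$, so
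$I(\epsilon N)\ge hN\epsilon/2$.
\end{proof}
\begin{remark}
The threshold $\beta_c$ cannot be increased, since the third claim fails for the magnetisation of
the ferromagnet with free boundary conditions when $\beta>\beta_c$. In the plane, both the scale
$N^{15/16}$ and the power $16$ are those of the critical Ising magnetisation (see \cite{CGN2}). In
particular, no Lipschitz observable of a planar spin glass or random field model of strength at
most $\beta_c$ fluctuates on a larger scale than the critical magnetisation does.
\end{remark}

\section{Proofs of concentration results}\label{SecProofs}
We first prove Theorems \ref{mainthm} and \ref{covthm} on a needle. We then pass to general systems
by Theorem \ref{needlethm}, and finally we deduce the tail and transportation bounds.

\subsection{Lipschitz functions on a needle}
The restriction of a $c$-Lipschitz function to the support of a needle is a $c$-Lipschitz function
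of the labels. So the following lemma says that both theorems hold for needles.
\begin{lemma}\label{ferrolemma}
Let $F\subset[N]$, $g\in\R^F$, and write $\av{\cdot}=\av{\cdot}_{F,g}$. Let
$f,f':\{-1,1\}^F\to\R$ be $c$-Lipschitz and $c'$-Lipschitz, respectively. Then
\[
\av{\ee^{f}}\av{\ee^{-f}}\le\big(\E_K\,\ee^{M_c/2}\big)^2,\qquad
|\Cov(f,f')|\le\frac14\sum_{i,j}c_ic'_j\,\E_K(\sigma_i\sigma_j).
\]
\end{lemma}
\begin{proof}
Let $S:=\frac12\sum_{i\in F}c_i\sigma_i$. Raising $\sigma_i$ increases $S$ by $c_i$, and changes
$f$ by at most $c_i$. Therefore the functions
\[U:=(S+f)/2,\qquad W:=(S-f)/2\]
are increasing, with $U+W=S$ and $U-W=f$. The FKG inequality gives
\[
\av{\ee^{f}}\le\av{\ee^{U}}\av{\ee^{-W}},\qquad
\av{\ee^{-f}}\le\av{\ee^{-U}}\av{\ee^{W}} .
\]
We multiply these, regroup the four factors, and apply the FKG inequality twice more, to obtain
\begin{equation}\label{eqregroup}
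\av{\ee^{f}}\av{\ee^{-f}}\le
\big(\av{\ee^{U}}\av{\ee^{W}}\big)\big(\av{\ee^{-U}}\av{\ee^{-W}}\big)
\le\av{\ee^{S}}\av{\ee^{-S}}.
\end{equation}
For $s\ge0$, inequality \eqref{eqDSS} and the Griffiths inequalities imply that
\begin{align*}
\frac{\dd}{\dd s}\log\big(\av{\ee^{sS}}\av{\ee^{-sS}}\big)
&=\frac12\sum_{i\in F}c_i\big(\av{\sigma_i}_{F,g+sc/2}-\av{\sigma_i}_{F,g-sc/2}\big)\\
&\le\sum_{i\in F}c_i\av{\sigma_i}_{F,sc/2}
\le\sum_{i\in[N]}c_i\av{\sigma_i}_{[N],sc/2}
=2\frac{\dd}{\dd s}\log\E_K\big(\ee^{sM_c/2}\big).
\end{align*}
Integrating over $[0,1]$ and using \eqref{eqregroup} proves the first inequality.

For the second, define $S'$ from $c'$ in the same way. By the FKG inequality,
\[
\Cov(S,S')-\Cov(f,f')=\tfrac12\Cov(S+f,S'-f')+\tfrac12\Cov(S-f,S'+f')\ge0 .
\]
The same holds with $-f$ in the place of $f$, and $\Cov(S,S')$ is bounded by \eqref{eqDSScov}.
\end{proof}

\subsection{Lipschitz functions of general systems}
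\begin{proof}[Proof of Theorem \ref{mainthm}]
Since $\lambda f$ is $|\lambda|c$-Lipschitz, and $\pi_K$ is symmetric, we can assume that
$\lambda=1$. Let $L:=(\E_K\,\ee^{M_c/2})^2$.

Suppose first that $\Omega$ is finite. Let $a:=\mu(\ee^f)$, and apply Theorem \ref{needlethm} with
$u=\ee^f-a$. We get $\mu=\sum_\alpha p_\alpha\mu_\alpha$, where every needle satisfies
$\mu_\alpha(\ee^f)=a$. By Lemma \ref{ferrolemma}, $\mu_\alpha(\ee^{-f})\le L/a$ for every $\alpha$.
Averaging over $\alpha$ gives $\mu(\ee^{-f})\le L/a$, which is \eqref{eqcomparison}.

In the general case, let $Y_{i,k}$, for $i\in[N]$ and $k\ge1$, be independent, with $Y_{i,k}$
distributed according to $\nu_i$. For $\mathbf k\in[n]^N$, let
$Y_{\mathbf k}:=(Y_{1,k_1},\dots,Y_{N,k_N})$. Write $\Psi(x):=\sum_{i<j}\psi_{ij}(x_i,x_j)$, and
let $\mu_n$ be the probability measure on $[n]^N$ proportional to $\exp(\Psi(Y_{\mathbf k}))$. For
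every realisation of the $Y_{i,k}$, the measure $\mu_n$ has strength at most $K$, and
$\mathbf k\mapsto f(Y_{\mathbf k})$ is $c$-Lipschitz. So \eqref{eqcomparison} holds for this
measure and this function.

If $G$ is bounded and measurable, then $n^{-N}\sum_{\mathbf k}G(Y_{\mathbf k})$ converges in $L^2$
to $\int G\,\dd\nu_1\cdots\dd\nu_N$. Indeed, two terms of the sum are independent unless their
indices agree in some coordinate, and this happens for at most a fraction $N/n$ of the pairs. The
functions $f$ and $\Psi$ are bounded. Applying this to $G=\ee^{\Psi}$ and $G=\ee^{\Psi\pm f}$, we
see that the two integrals with respect to $\mu_n$ converge in probability to $\mu(\ee^{f})$ and
$\mu(\ee^{-f})$. The inequality follows. The case of equality is immediate from the symmetry of
$\pi_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{covthm}]
By the approximation just described, we can assume that $\Omega$ is finite. Apply Theorem
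\ref{needlethm} with $u=f-\mu(f)$. Since $\mu_\alpha(u)=0$,
\[
\Cov_\mu(f,f')=\mu(uf')=\sum_\alpha p_\alpha\mu_\alpha(uf')
=\sum_\alpha p_\alpha\Cov_{\mu_\alpha}(f,f'),
\]
and each covariance on the right is bounded by Lemma \ref{ferrolemma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tailthm}]
We can assume that $\E_\mu(f)=0$. Then $\E_\mu(\ee^{-2\lambda f})\ge1$ by Jensen's inequality, so
Theorem \ref{mainthm} gives
\[\E_\mu\big(\ee^{2\lambda f}\big)\le\ee^{2\Lambda_c(\lambda)}\quad\text{for }\lambda\ge0.\]
Markov's inequality and optimisation over $\lambda$ prove the first inequality in \eqref{eqtail}.
Next, $\Lambda_c''(\lambda)$ is the variance of $M_c$ in the field $\lambda c$, which is at most
$V_c$ by \eqref{eqDSScov}. Since $\Lambda_c(0)=\Lambda_c'(0)=0$, it follows that
$\Lambda_c(\lambda)\le\lambda^2V_c/2$ and $I_c(t)\ge t^2/(2V_c)$.

If $f$ is additive, then the probability measure proportional to $\ee^{\lambda f}\mu$ belongs to
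$\G(K)$ for every $\lambda$. By Theorem \ref{covthm}, the second derivative of
$\log\E_\mu(\ee^{\lambda f})$ is at most $V_c/4$. Hence
$\E_\mu(\ee^{\lambda f})\le\exp(\lambda^2V_c/8)$, which gives \eqref{eqhoeffding}. For the lower
tails, we replace $f$ by $-f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isothm}]
Let $f$ be $c$-Lipschitz, and $\lambda\ge0$. By the variational formula for the relative entropy,
and Theorem \ref{mainthm},
\begin{align*}
2\lambda\big(\rho_1(f)-\rho_2(f)\big)
&\le D(\rho_1\|\mu)+D(\rho_2\|\mu)+\log\Big(\mu\big(\ee^{2\lambda f}\big)\mu\big(\ee^{-2\lambda f}\big)\Big)\\
&\le D(\rho_1\|\mu)+D(\rho_2\|\mu)+2\Lambda_c(\lambda).
\end{align*}
Taking the supremum over $f$, using Kantorovich duality, and then the supremum over $\lambda$, we
obtain \eqref{eqtransport}. For \eqref{eqiso}, we can assume that both sets have positive measure,
and choose $\rho_1=\mu(\cdot|A)$ and $\rho_2=\mu(\cdot|B)$. Then the left hand side of
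\eqref{eqtransport} equals $-\log(\mu(A)\mu(B))$, while $W_1(\rho_1,\rho_2)\ge d_c(A,B)$, and $I_c$
is non-decreasing.
\end{proof}

\end{document}
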